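# The exact order of the advantage over Goemans–Williamson for bounded-degree Max-Cut

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the Unique Games Conjecture and NP ⊄ BPP, we show that the best polynomial-time approximation ratio for Max-Cut on graphs of maximum degree $d$ is
$$\alpha_{GW}+\Theta\!\left(\frac{1}{d\sqrt{\log\log d}}\right).$$
The best previous bounds on the second term were $\Omega(1/(d\log d))$ and $O(\log^2 d/d)$. The algorithm is unconditional and applies to weighted Max-2Lin. The hardness holds for simple unweighted graphs. In particular, an advantage of order $1/d$ is not achievable.

## 1. Introduction

An instance of Max-2Lin has variables $x_i\in\{\pm1\}$ and constraints $x_ix_j=b_e$, where $e=ij$ has weight $w_e>0$. Max-Cut is the case $b_e=-1$. The instance has *degree at most $d$* if every variable occurs in at most $d$ constraints. The Goemans–Williamson ratio [GW] is
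$$\alpha_{GW}=\min_{-1<\rho\le1}\frac{1/2+\arcsin(\rho)/\pi}{(1+\rho)/2}\approx0.878 .$$
The minimum is attained only at $\rho_*\approx0.689$. Let $s_*$ and $c_*$ be the numerator and denominator at $\rho_*$.

### Previous results

The table lists the known bounds on the amount by which $\alpha_{GW}$ can be beaten at degree $d$.

| Work | Algorithm | Unique Games hardness |
|---|---|---|
| Feige, Karpinski, Langberg [FKL] | $\Omega(1/d^4)$ | |
| Florén [Flo] | $\Omega(1/d^3)$ | |
| Hsieh, Kothari [HK] | $\Omega(1/(d^2\log d))$ | |
| Trevisan [Tre] with [KKMO] | | $O(1/\sqrt d)$ |
| Buhai et al. [BGH+] | $\Omega(1/(d\log d))$ | $O(\log^2 d/d)$ |

To our knowledge, the last row is the state of the art. Later work of Ghosh [Gho] obtains an advantage of $\Omega(1/d)$ for Max 2-SAT, but does not improve the bounds for Max-Cut.

### New results

For $d\ge16$ put
$$\varepsilon_d=\frac1{d\sqrt{\log\log d}} .$$

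**Theorem 1.** There is an absolute constant $c>0$ and a randomized polynomial-time algorithm with the following guarantee. On every weighted Max-2Lin instance of degree at most $d$, it returns an assignment of expected value at least $(\alpha_{GW}+c\,\varepsilon_d)\,\mathrm{OPT}$. The polynomial bounding the running time does not depend on $d$.

A *unique game* is a biregular bipartite graph on $U\cup V$ with a permutation $\pi_{uv}$ of $[R]$ on each edge. A labeling $\lambda$ satisfies the edge $uv$ if $\lambda(u)=\pi_{uv}(\lambda(v))$. The *value* of the game is the largest fraction of edges satisfied by a labeling.

The Unique Games Conjecture (UGC) says that for every $\delta>0$ there is an $R$ for which it is NP-hard to distinguish value at least $1-\delta$ from value at most $\delta$. Necessarily $R\ge1/\delta$. A proof has been announced in [Ope]; we do not use it.

**Theorem 2.** There is an absolute constant $C$ such that for every sufficiently large $d$ there is a $\delta>0$ with the following property. For each fixed $R\ge1/\delta$, a randomized polynomial-time reduction maps unique games with $R$ labels to simple unweighted graphs $G$ of maximum degree at most $d$. With probability at least $0.9$:

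- if the game has value at least $1-\delta$, some cut contains at least a $c_*-Cd^{-2}$ fraction of the edges of $G$;
- if the game has value at most $\delta$, every cut contains at most an $s_*+C\varepsilon_d$ fraction of the edges of $G$.

**Corollary.** Assume UGC and NP ⊄ BPP, as in [BGH+]. Then the optimal approximation ratio at degree $d$ is $\alpha_{GW}+\Theta(\varepsilon_d)$, both for Max-Cut and for weighted Max-2Lin.

### Outline and credit

Consider a vertex lying on the rounding hyperplane, and let its neighbors vote on which side it should take. The advantage is governed by the variance of the average vote. For independent neighbors this variance is $1/d$. We show that its smallest possible order is $\varepsilon_d$.

- Section 2 proves the lower bound using degree-4 sum-of-squares constraints. Its last step is the Schur-power argument of [HK], which alone gives $\Omega(1/(d\sqrt{\log d}))$.
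- Section 3 turns this bound into a gain of the same order, using a simple flipping rule. The restriction to nearly tight edges is from [FKL]. The smoothed vote of [BGH+] serves as a test function in the analysis.
- Section 4 constructs neighborhoods with vote variance $O(\varepsilon_d)$, using subset sums on the circle.
- Sections 5 and 6 sparsify the graph of [KKMO] using these correlated neighborhoods in place of independently sampled edges. The idea of comparing a cut with nearby threshold functions is from [BGH+].

### Notation and cited tools

The letters $c,C$ denote positive absolute constants that may change from line to line. We do not optimize them. We write $t_+=\max(t,0)$ and $\operatorname{cl}(t)=\max(-1,\min(1,t))$, and set $\operatorname{sgn}0=1$. The standard Gaussian density is $\varphi$. The noise operator, on the cube or on Gaussian space, is $T_\rho$. Low-degree influences are $\mathrm{Inf}_i^{\le r}(g)=\sum_{S\ni i,\,|S|\le r}\hat g(S)^2$.

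Besides the central limit and Berry–Esseen theorems, we use the following results. See [OD] for (T1) and (T3).

**(T1)** We have $\frac2\pi\arcsin t=\sum_{m\text{ odd}}\omega_mt^m$, with $\omega_m=\Theta(m^{-3/2})$ positive. Let $h_j$ be jointly Gaussian standard normals with correlations $\gamma_{jl}$. For odd $m$, the degree-$m$ Hermite component of $\sum_jp_j\operatorname{sgn}h_j$ has squared norm $\omega_m\sum_{j,l}p_jp_l\gamma_{jl}^m$. The even components vanish.

**(T2)** ([Bor]; [MN, Corollary 1.9].) Fix $0<\rho<1$. If $f:\mathbb R^n\to[-1,1]$ has Gaussian mean zero, then its *deficit* $\operatorname{def}(f)=\frac2\pi\arcsin\rho-\langle f,T_\rho f\rangle$ is nonnegative. As $\operatorname{def}(f)\to0$, the $L^1$ distance from $f$ to the nearest $\pm1$-indicator of a half-space tends to $0$, uniformly in $n$ and $f$.

**(T3)** (Hypercontractivity.) $\|T_{\sqrt\rho}f\|_2\le\|f\|_{1+\rho}$.

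**(T4)** (Invariance [MOO].) Fix $r$ and a continuous function $\Xi:\mathbb R^2\to\mathbb R$ of polynomial growth. Let $P,Q$ be multilinear polynomials of degree at most $r$, with $L^2$ norm at most $1$ and all influences at most $\tau$. Then the values of $\mathbb E\,\Xi(P,Q)$ on the cube and on Gaussian space differ by $o(1)$ as $\tau\to0$, uniformly in $P$ and $Q$. This form follows from the one-polynomial form by the Cramér–Wold device and hypercontractive moment bounds.

## 2. Odd moments of biased bits

Let $n\le d$ and $r_1,\dots,r_n\in[2,3]$. Consider variables $u_j\in\{r_j,-1/r_j\}$, so that
$$u_j^2=1+\kappa_ju_j,\qquad\kappa_j=r_j-1/r_j\ge3/2 .$$
Let $\tilde{\mathbb E}$ be a degree-4 pseudo-expectation. This is a linear functional on polynomials of degree at most 4 that respects these relations, with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}P^2\ge0$ whenever $\deg P\le2$. Assume $\tilde{\mathbb E}u_j=0$. Then $\tilde{\mathbb E}u_j^2=1$ and $\tilde{\mathbb E}u_j^3=\kappa_j$.

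Put $\gamma_{jl}=\tilde{\mathbb E}u_ju_l$. Then $\Gamma=(\gamma_{jl})$ is a correlation matrix. Every nonnegative function of a single $u_j$ is the square of an affine function of $u_j$. Applying this to $u_j+1/r_j$ and to $9-u_j^2$ gives
$$\gamma_{jl}\ge-\frac1{r_jr_l}\ge-\frac14,\qquad\tilde{\mathbb E}[u_j^2P^2]\le9\,\tilde{\mathbb E}P^2\quad\text{for affine }P.\tag{1}$$

Fix a probability vector $(p_j)$, and set
$$q_m=\sum_{j,l}p_jp_l\gamma_{jl}^m,\qquad K=\lceil\log_2\log_2d\rceil,\qquad L=320K .$$
The Schur product theorem gives $q_m\ge0$.

**Proposition 3.** $\displaystyle\sum_{m\le L,\ m\text{ odd}}q_m\ge K/d$.

Let $U=\operatorname{diag}(u_j)$, and define $\Phi(X)=\tilde{\mathbb E}[UXU]=\Gamma\circ X$, the entrywise product. The map $\Phi$ preserves positive semidefiniteness, the trace and the identity matrix. Hence $\|\Phi(X)\|\le\|X\|$ for $X\succeq0$, where $\|\cdot\|$ is the operator norm.

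**Lemma 4.** For every $X\succeq0$ and every orthogonal projection $P$,
$$\tfrac1{20}\operatorname{tr}X\le\operatorname{tr}\big((I-P)\Phi(X)\big)+\|X\|\operatorname{tr}\big(P\Phi(P)\big).$$

*Proof.* Call the two terms on the right $a$ and $b$. On matrices whose entries have degree at most 2, the form $\langle M,N\rangle=\tilde{\mathbb E}\operatorname{tr}(M^{\mathsf T}N)$ is positive semidefinite. Write $|M|$ for its seminorm. By (1), $|UM|\le3|M|$ whenever $M$ has affine entries.

Take $M=UX^{1/2}$, $M_1=PM$ and $M_0=(I-P)M$. Then $|M_1|^2\le|M|^2=\operatorname{tr}X$ and $|M_0|^2=a$. Moreover,
$$\tfrac32\operatorname{tr}X\le\sum_j\kappa_jX_{jj}=\langle M,UM\rangle=\langle M_0,U(M+M_1)\rangle+\langle M_1,UM_1\rangle .$$
The first term on the right is at most $6\sqrt{a\operatorname{tr}X}$. By cyclicity of the trace, the second equals
$$\langle PUP,UXU\rangle\le3\,|PUP|\,|XU|=3\sqrt{\operatorname{tr}(P\Phi(P))\operatorname{tr}X^2}\le3\sqrt{b\operatorname{tr}X}.$$
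Thus $\frac94\operatorname{tr}X\le(6\sqrt a+3\sqrt b)^2\le45(a+b)$. ∎

*Proof of Proposition 3.* Let $A_0=(\sqrt{p_jp_l})_{j,l}$ and $A_k=\Phi^k(A_0)$. Then $A_k\succeq0$, $\operatorname{tr}A_k=1$ and $\operatorname{tr}(A_kA_{k'})=q_{k+k'}$. Put $s=80K$. We may assume that
$$\sum_{k=0}^{s-1}q_{2k+3}<K/d,\tag{2}$$
since otherwise we are done.

For a binary string $\sigma$ with $i$ ones, let $\Lambda_\sigma=d^{\,2^{-i}}$. We define matrices $X_\sigma\succeq0$ with $\|X_\sigma\|\le\Lambda_\sigma/d$, starting from $X_\varnothing=A_0$. Given $X_\sigma$, let $Y_\sigma=\Phi(X_\sigma)$. Let $P$ be the spectral projection of $Y_\sigma$ onto the eigenvalues greater than $\sqrt{\Lambda_\sigma}/d$, and set
$$X_{\sigma0}=PY_\sigma,\qquad X_{\sigma1}=(I-P)Y_\sigma .$$
The norm bounds persist, and $\sum_{|\sigma|=k}X_\sigma=A_k$. Since $P\preceq d\Lambda_\sigma^{-1/2}Y_\sigma$, Lemma 4 gives
$$\tfrac1{20}\operatorname{tr}X_\sigma\le\operatorname{tr}X_{\sigma1}+d\operatorname{tr}\big(Y_\sigma\Phi(Y_\sigma)\big).\tag{3}$$
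The trace of a product of two positive semidefinite matrices is nonnegative. Therefore
$$\sum_{|\sigma|=k}\operatorname{tr}\big(Y_\sigma\Phi(Y_\sigma)\big)\le\operatorname{tr}(A_{k+1}A_{k+2})=q_{2k+3}.$$

The numbers $\operatorname{tr}X_\sigma$ are the prefix probabilities of a random binary string. Call $\sigma$ *active* if it has fewer than $K$ ones. Let $\mu_k$ be the probability that the prefix of length $k$ is active. This is nonincreasing in $k$.

Along any string, an active prefix is followed by a one at most $K$ times. Sum (3) over all active $\sigma$ of length less than $s$, and use (2). This gives $s\mu_s/20\le K+K$, so $\mu_s\le1/2$.

Let $X$ be the sum of $X_\sigma$ over the inactive strings of length $s$. Each of these has $\Lambda_\sigma\le2$. Hence
$$0\preceq X\preceq A_s,\qquad\tfrac12\le\operatorname{tr}X\le1,\qquad\operatorname{tr}X^2\le\|X\|\le2^{s+1}/d .$$
For odd $m\in[s,2s]$, the bound $\gamma_{jl}\ge-1/4$ now gives
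$$q_{2s+m}\ge\operatorname{tr}\big(X\Phi^m(X)\big)=\sum_{j,l}X_{jl}^2\gamma_{jl}^m\ge\frac{(\operatorname{tr}X)^2}d-4^{-m}\operatorname{tr}X^2\ge\frac1{8d}.$$
There are $40K$ such values of $m$, and each has $2s+m\le L$. ∎

## 3. The algorithm

1. Solve the degree-4 sum-of-squares relaxation over $\{\pm1\}$ variables, obtaining $\tilde{\mathbb E}$. For $e=ij$ put $\rho_e=b_e\tilde{\mathbb E}x_ix_j$. Call $e$ *tight* if $\rho_e\in[3/5,4/5]$.
2. Draw a centered Gaussian vector $z$ with covariances $\tilde{\mathbb E}x_ix_j$. Set $x^0_i=\operatorname{sgn}z_i$.
3. Let $W_i$ be the weight of the tight constraints at $i$. Let $B_i$ be the weight of the tight constraints $ij$ that $x^0$ violates and that have $|z_j|>|z_i|$. Obtain $x^1$ from $x^0$ by flipping every $i$ with $B_i>W_i/2$.
4. Return the better of $x^0$ and $x^1$.

As usual, we ignore the exponentially small errors from finite precision.

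Let $\mathrm{val}_T$ denote the satisfied weight of tight constraints. Then
$$\mathrm{val}_T(x^1)-\mathrm{val}_T(x^0)\ge\sum_i(2B_i-W_i)_+ .\tag{4}$$
To see this, perform the flips one at a time in increasing order of $|z_i|$. When $i$ is flipped, the constraints counted in $B_i$ are still violated. So this flip gains at least $B_i$ and loses at most $W_i-B_i$.

The next two statements bound the expectation of each term in (4).

**Lemma 5.** Let $f$ be a bounded smooth function of a standard Gaussian vector $g$, with bounded gradient. Let $a,e$ be unit vectors, and put $h=\langle a,g\rangle$. Then
$$\langle a,e\rangle\,\mathbb E(|f|-|h|)_+\le\tfrac32\big(\mathbb Ef^2+\mathbb E(\partial_ef)^2\big).$$

*Proof.* The function $H(y,h)=2\int_0^h(|y|-|t|)_+\,dt$ is $C^1$. It satisfies $|H|\le y^2$ and $|\partial_yH|\le2|y|$. Put $\xi=\langle e,g\rangle$. Gaussian integration by parts gives $\mathbb E[\xi H(f,h)]=\mathbb E[\partial_e(H(f,h))]$, and hence
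$$2\langle a,e\rangle\,\mathbb E(|f|-|h|)_+\le\mathbb E|\xi|f^2+2\,\mathbb E|f\,\partial_ef| .$$
A second integration by parts gives
$$\mathbb E\xi^2f^2=\mathbb Ef^2+2\,\mathbb E[\xi f\partial_ef]\le\mathbb Ef^2+\tfrac12\mathbb E\xi^2f^2+2\,\mathbb E(\partial_ef)^2 .$$
So $\mathbb E\xi^2f^2\le2\,\mathbb Ef^2+4\,\mathbb E(\partial_ef)^2$. Now use $|\xi|\le(1+\xi^2)/2$ and $2|f\partial_ef|\le f^2+(\partial_ef)^2$. ∎

**Proposition 6.** Let $\Gamma$ and $(p_j)$ be as in Section 2. Let $(h_j)$ be centered Gaussian with covariance $\Gamma$, and put $\Psi(t)=\sum_jp_j\operatorname{sgn}(h_j-t)$. Then
$$\mathcal G:=\mathbb E\int_0^1\Psi(t)_+\,dt\ge c\,\varepsilon_d .$$

*Proof.* Write $h_j=\langle a_j,g\rangle$ with unit vectors $a_j$, and let $\psi=\Psi(0)$. For all real $h,t$,
$$\int_0^t\operatorname{sgn}(h-t')\,dt'=|h|-|h-t|\ge t\operatorname{sgn}h-2(|t|-|h|)_+ .$$
For $|t|\le1$ we also have $\int_0^t\Psi\le\int_0^1\Psi_++\int_{-1}^0(-\Psi)_+$. By the symmetry $g\mapsto-g$, both integrals on the right have mean $\mathcal G$. So every function $f(g)$ with $|f|\le1$ satisfies
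$$2\mathcal G\ge\mathbb E[f\psi]-2\sum_jp_j\,\mathbb E(|f|-|h_j|)_+ .\tag{5}$$

*The test function.* Let $F=T_{e^{-1/L}}\psi$. It is smooth, has bounded gradient, and satisfies $|F|\le1$. By (T1) and Proposition 3,
$$A:=\mathbb E[F\psi]=\sum_{m\text{ odd}}e^{-m/L}\omega_mq_m\ge cL^{-3/2}K/d\ge c\,\varepsilon_d .$$
The same expansion gives $\mathbb EF^2\le A$ and $\mathbb E|\nabla F|^2=\sum_mme^{-2m/L}\omega_mq_m\le LA$. We use $f=\lambda F$ in (5), with $0<\lambda\le1$.

*The error term.* The matrix $\sum_jp_ja_ja_j^{\mathsf T}$ has trace 1. Let $\mathcal V$ be the span of its eigenvectors with eigenvalue above $1/L$, so that $\dim\mathcal V\le L$. Let $a_j'$ be the projection of $a_j$ onto $\mathcal V^\perp$. Then $\sum_jp_ja_j'a_j'^{\mathsf T}\preceq I/L$. Put $J=\{j:|a_j'|<1/4\}$ and $\theta=\sum_{j\in J}p_j$.

For $j\notin J$, Lemma 5 with $e=a_j'/|a_j'|$ gives
$$\mathbb E(|f|-|h_j|)_+\le6\big(\mathbb Ef^2+16\,\mathbb E\langle a_j',\nabla f\rangle^2\big).$$
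With weights $p_j$, these terms sum to at most $102\lambda^2A$. For $j\in J$, Lemma 5 with $e=a_j$ gives the bound $3\lambda^2LA$. Therefore
$$2\mathcal G\ge\lambda A-204\lambda^2A(1+\theta L).$$
Choosing $\lambda=1/(408(1+\theta L))$ yields $\mathcal G\ge cA/(1+\theta L)$. This finishes the proof if $\theta\le1/L$.

*The low-dimensional case.* Suppose $\theta>1/L$. We show that $A$ is then much larger, in the spirit of [CGL]. Cover the unit ball of $\mathcal V$ by $9^L$ balls of radius $1/4$. Some subset of $J$ of weight at least $9^{-L}/L\ge18^{-L}$ has all its vectors $a_j$ within distance $1/2$ of one point. Within this subset, $\gamma_{jl}\ge1/2$. For $m=10L+1$, (1) gives
$$q_m\ge18^{-2L}2^{-m}-4^{-m}\ge4^{-m}.$$
Hence $A\ge e^{-CL}$, and so $\mathcal G\ge(\log d)^{-C}\ge c\,\varepsilon_d$. ∎

*Proof of Theorem 1.* Fix $i$ with $W_i>0$. For each tight constraint $e=ij$ put
$$p_e=\frac{w_e}{W_i},\qquad r_e=\sqrt{\frac{1+\rho_e}{1-\rho_e}}\in[2,3],\qquad u_e=\frac{\rho_e-b_ex_ix_j}{\sqrt{1-\rho_e^2}},\qquad h_e=\frac{\rho_ez_i-b_ez_j}{\sqrt{1-\rho_e^2}} .$$
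Then $u_e\in\{r_e,-1/r_e\}$ and $\tilde{\mathbb E}u_e=0$. Since $x_i^2=1$, polynomials of degree at most 2 (respectively 4) in the $u_e$ have degree at most 2 (respectively 4) in $x$. So Section 2 applies. The Gaussians $h_e$ are independent of $z_i$, and $\mathbb Eh_eh_{e'}=\tilde{\mathbb E}u_eu_{e'}$.

When $z_i>0$, the constraint $e$ is counted in $B_i$ exactly when $b_ez_j<-z_i$, that is, when $h_e>r_ez_i$. In that case $2B_i-W_i\ge W_i\Psi(3z_i)$ almost surely. Integrating over $z_i\in(0,1/3)$ and using Proposition 6 gives
$$\mathbb E(2B_i-W_i)_+\ge c\,\varepsilon_dW_i .$$

Let $S_T$ and $S_N$ be the contributions of the tight and the remaining constraints to the relaxation value $S\ge\mathrm{OPT}$. Hyperplane rounding has ratio at least $\alpha_{GW}$ on every constraint. On constraints that are not tight it has ratio at least $\alpha_{GW}+c_1$, for an absolute constant $c_1>0$. Let $\epsilon=c\,\varepsilon_d$ with $c$ small. By (4),
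$$\mathbb E\,\mathrm{val}(x^0)\ge\alpha_{GW}S+c_1S_N,\qquad\mathbb E\,\mathrm{val}(x^1)\ge(\alpha_{GW}+\epsilon)S_T .$$
If $S_N\ge\epsilon S/2$, the first bound proves the theorem. Otherwise the second bound is at least $(\alpha_{GW}+\epsilon/2)S$. ∎

## 4. Biased bits with a small vote variance

The following construction shows that the $\log\log d$ in Section 2 is necessary, even for true probability distributions.

**Proposition 7.** Let $p\in[1/10,1/5]$ be rational, let $N\ge2$, and put $D=2^N$. There is a distribution on $\{0,1\}^D$, with rational probabilities and all marginals equal to $p$, whose correlation matrix satisfies
$$\frac1{D^2}\sum_{j,l}\frac2\pi\arcsin\gamma_{jl}\le\frac C{D\sqrt{\log N}} .$$

*Proof.* Let $\theta,\xi_1,\dots,\xi_N\in[0,1]$ be independent. Take $\theta$ uniform, and give each $\xi_i$ the density $6t(1-t)$. For integers $k\ne0$,
$$\mathbb Ee^{2\pi\mathrm ik\xi_i}=-b_k,\qquad b_k=\frac3{\pi^2k^2}\in(0,1).$$
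Index the coordinates by sets $S\subseteq[N]$. Let $Y_S=1$ if the fractional part of $\theta+\sum_{i\in S}\xi_i$ is less than $p$, and let $Y_S=0$ otherwise.

Each $Y_S$ has mean $p$. All probabilities are sums of integrals of rational polynomials over rational polytopes, so they are rational.

The squared Fourier coefficients of $(\mathbf 1_{[0,p)}-p)/\sqrt{p(1-p)}$ form a probability distribution $\nu$ on $\mathbb Z\setminus\{0\}$, with $\nu(k)\le C/k^2$. Averaging over $\theta$ and then over the $\xi_i$ gives
$$\gamma_{SS'}=\mathbb E_{k\sim\nu}(-b_k)^{|S\triangle S'|}.$$

Let $m$ be odd, and put $Z=b_{k_1}\cdots b_{k_m}$ with $k_1,\dots,k_m$ drawn independently from $\nu$. Then
$$\sum_{S'}\gamma_{SS'}^m=\mathbb E\sum_{S'}(-Z)^{|S\triangle S'|}=\mathbb E(1-Z)^N .$$
Since $\mathbb E\log(1/Z)\le Cm$, Markov's inequality gives
$$\mathbb E(1-Z)^N\le\Pr[Z\le N^{-1/2}]+e^{-\sqrt N}\le Cm/\log N .$$
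This expectation is also at most 1. By (T1), the quantity to be bounded is at most
$$\frac CD\sum_{m\ge1}m^{-3/2}\min\Big(1,\frac m{\log N}\Big)\le\frac C{D\sqrt{\log N}} .\qquad∎$$

## 5. A weighted form of Majority Is Stablest

In this section $\rho=\rho_*$. Let $f$ be a $[-1,1]$-valued function on the cube or on Gaussian space. For a unit vector $w$, put $z=\langle w,\cdot\rangle$ and
$$\mathcal D(f,w)=\mathbb E\big[|f-\operatorname{sgn}z|\,|\operatorname{cl}z|\big]=\mathbb E|\operatorname{cl}z|-\mathbb E[f\operatorname{cl}z]\in[0,2].$$
This quantity is affine in $f$ and 2-Lipschitz in $w$.

We need the deficit to control $\mathcal D$ with no logarithmic loss. An estimate of this type was conjectured by Eldan [Eld], and a version appears in Heilman's preprint [Hei]. We derive the case we need from (T2).

**Lemma 8.** There is an absolute constant $\delta_0>0$ with the following property. Let $f:\mathbb R^n\to[-1,1]$ be odd with $\operatorname{def}(f)\le\delta_0$, and let $b=\mathbb E[f(g)g]$. Then $|b|\ge1/2$ and $\operatorname{def}(f)\ge c\,\mathcal D(f,b/|b|)$.

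*Proof.* All $o(\cdot)$ terms refer to $\operatorname{def}(f)\to0$ and are uniform in $n$ and $f$. By (T2), $f$ is within $o(1)$ in $L^2$ of the $\pm1$-indicator of a half-space of measure $1/2+o(1)$. Hence $|b|=\sqrt{2/\pi}-o(1)$.

Use coordinates $(z,y)$, with $z$ in the direction of $b$. Let $\Delta=f-\operatorname{sgn}z$. Then $z\Delta\le0$, and $\mathbb E|\Delta z|=\sqrt{2/\pi}-|b|=o(1)$.

The function $\sigma=T_\rho\operatorname{sgn}$ is odd and smooth. It satisfies $|\sigma|\asymp|\operatorname{cl}|$ and $\sigma'(0)=2\varphi(0)\rho/\sqrt{1-\rho^2}$. Put $\kappa=\mathbb E|\Delta\,\sigma(z)|$. Then $\kappa=o(1)$ and $\kappa\asymp\mathcal D(f,b/|b|)$. We may assume $\kappa>0$. Expanding the quadratic form gives
$$\operatorname{def}(f)=2\kappa-\|T_{\sqrt\rho}\Delta\|_2^2 .$$
It therefore suffices to prove that $\|T_{\sqrt\rho}\Delta\|_2^2\le(2\rho^2+o(1))\kappa$.

Let $s=\kappa^{(1-\rho)/4}=o(1)$. Write $\Delta=\Delta_1+\Delta_2$, where $\Delta_1=\Delta\mathbf 1_{|z|\le s}$.

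*Away from the hyperplane.* We have $|\Delta_2|\le2$ and $\|\Delta_2\|_1\le C\kappa/s$. By (T3),
$$\|T_{\sqrt\rho}\Delta_2\|_2^2\le C(\kappa/s)^{2/(1+\rho)}=C\kappa^{(3+\rho)/(2+2\rho)}=o(\kappa).\tag{6}$$

*Near the hyperplane.* Put $m_\pm(y)=\mathbb E_z[|\Delta_1|\mathbf 1_{\pm z>0}]$ and $e(y)=\mathbb E_z\Delta_1=m_--m_+$. A measure on $[0,\infty)$ with mass $m$ and density at most $2\varphi(0)$ has first moment at least $m^2/(4\varphi(0))$. Also $\sigma(z)=(1+o(1))\sigma'(0)z$ for $|z|\le s$. Hence
$$\|e\|_2^2\le\mathbb E(m_+^2+m_-^2)\le(1+o(1))\frac{2\sqrt{1-\rho^2}}\rho\,\kappa .\tag{7}$$

The function $e$ is odd. By the choice of $z$ we have $\mathbb E[\Delta y]=0$, so $\mathbb E[e(y)y]=-\mathbb E[\Delta_2y]$. By (6), this vector has squared norm $o(\kappa)$. The rest of $e$ has Hermite degree at least 3. Thus
$$\|T_{\sqrt\rho}e\|_2^2\le\rho^3\|e\|_2^2+o(\kappa).\tag{8}$$

In one dimension, $T_{\sqrt\rho}v=\mathbb E_z[v(z)k_z]$, where $k_z\in L^2(\varphi)$ is given by the Mehler kernel. The inner product $\langle k_z,k_{z'}\rangle$ is the Mehler kernel of $T_\rho$. It is continuous, and it equals $(1-\rho^2)^{-1/2}$ at $(0,0)$. In particular, $\sup_{|z|\le s}\|k_z-k_0\|=o(1)$.

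Applying $T_{\sqrt\rho}$ to $\Delta_1(\cdot,y)$ therefore gives $e(y)k_0$, up to an error of norm $o(1)\,(m_+(y)+m_-(y))$. Next apply the contraction $T_{\sqrt\rho}$ in the variables $y$. By (7) and (8),
$$\|T_{\sqrt\rho}\Delta_1\|_2^2\le\frac{\|T_{\sqrt\rho}e\|_2^2}{\sqrt{1-\rho^2}}+o(\kappa)\le(2\rho^2+o(1))\kappa .$$
Together with (6), this proves the lemma. ∎

Call a unit vector $w$ *$\eta$-regular* if $\|w\|_\infty\le\eta$.

**Lemma 9.** There is an absolute constant $c_0>0$ such that for every $\eta>0$ there are $r$ and $\tau>0$ with the following property. Suppose $R\ge\eta^{-2}$ and $g:\{\pm1\}^R\to[-1,1]$ satisfies $\max_i\mathrm{Inf}_i^{\le r}(g)\le\tau$. Then for some $\eta$-regular $w$,
$$\langle g,T_{-\rho_*}g\rangle\ge-\tfrac2\pi\arcsin\rho_*+c_0\,\mathcal D(g,w)-\eta .$$

*Proof.* Replacing $g$ by its odd part leaves $\mathcal D$ unchanged. It does not increase the left side or the influences. So assume that $g$ is odd, in which case the left side is $-\langle g,T_\rho g\rangle$.

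Choose $\nu$ small in terms of $\eta$, then $r$ with $(1-\nu)^r\le\nu$, and then $\tau$ sufficiently small. Let $P$ be the part of $T_{1-\nu}g$ of degree at most $r$. On the cube, $\|P-T_{1-\nu}g\|_2\le\nu$, and hence $\|P-\operatorname{cl}P\|_2\le\nu$.

On Gaussian space, let $f=\operatorname{cl}P$. This function is odd, and (T4) gives $\|f-P\|_2\le2\nu$. The polynomial $P$ has the same noise stability in both spaces. Therefore $\langle f,T_\rho f\rangle=\langle g,T_\rho g\rangle+O(\nu)$.

If $\operatorname{def}(f)>\delta_0$, any $\eta$-regular $w$ works, provided that $c_0\le\delta_0/2$.

Otherwise apply Lemma 8. The vector $b'$ of linear coefficients of $P$ satisfies $|b'-b|\le2\nu$ and $\|b'\|_\infty\le\sqrt\tau$. Thus $w=b'/|b'|$ is $4\sqrt\tau$-regular, and
$$\operatorname{def}(f)\ge c\,\mathcal D(f,w)-O(\nu).$$
By (T4) for the pair $(P,\langle w,\cdot\rangle)$, we have $\mathcal D(f,w)=\mathcal D(T_{1-\nu}g,w)+O(\nu)$. Finally, for $(1-\nu)$-correlated strings $x,x'$,
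$$|\mathcal D(T_{1-\nu}g,w)-\mathcal D(g,w)|\le\mathbb E|\langle w,x-x'\rangle|\le\sqrt{2\nu}.$$
These estimates prove the lemma. ∎

## 6. The reduction

### 6.1 Construction

Let $D=2^N$ be the largest power of two not exceeding $d^{1/20}$. Put $k=\lfloor d/D\rfloor$ and $d'=kD$. Then
$$k\ge\tfrac12d^{19/20},\qquad d/2\le d'\le d,\qquad\log N=\Theta(\log\log d).$$
Fix a rational $\rho$ with $|\rho-\rho_*|\le d^{-2}$. Let $\mathcal Y$ be the distribution of Proposition 7 with $p=(1-\rho)/2$. Choose $\eta\le d^{-2}$ sufficiently small in terms of $d$ and $\mathcal Y$. Then choose $\delta\le\eta^2$ sufficiently small.

**Types and blocks.** A *type* is an element of $\mathcal T=V\times\{\pm1\}^R$. For an edge $uv$ of the game, write $[v,x]_u$ for the type $(v,x\circ\pi_{uv})$. Given a type $\alpha$ with first coordinate $v$, sample a *block* as follows.

1. Choose a uniform neighbor $u$ of $v$, and a uniform neighbor $v'$ of $u$. Define $x$ by $\alpha=[v,x]_u$.
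2. Draw $Y^1,\dots,Y^R$ independently from $\mathcal Y$.
3. For $j\in[D]$, set $x^{(j)}_i=x_i(2Y^i_j-1)$ and $\beta_j=[v',x^{(j)}]_u$. The block is $(u;\beta_1,\dots,\beta_D)$.

Suppose $\alpha$ is uniform. Then $u$ is uniform, $v$ and $v'$ are independent neighbors of $u$, and $x,x^{(j)}$ are uniform $(-\rho)$-correlated strings. So the law of $(u,\alpha,\beta_j)$ does not depend on $j$, and it is symmetric in the two types. This is the edge distribution of [KKMO]. We write $(u,\alpha,\beta)$ for a triple with this law. Note that $\Pr[\alpha=\beta]\le0.9^R\le\eta$.

**Vertices.** Each vertex is labeled by a type and $k$ blocks. We choose multiplicities so that a uniform vertex has *exactly* the following law: its type is uniform, and given the type, its blocks are independent samples as above.

Since $d$ and $R$ are fixed, the probabilities in this law have a polynomially bounded common denominator $n_0$. We take $n=Mn_0$ vertices, where $M$ is a sufficiently large constant depending on $d$ and $\eta$. Let $\mu$ be the uniform probability measure on the vertices. We regard functions of types as functions of vertices.

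**Edges.** A vertex of type $\alpha$ has $d'$ *ports*, one for each entry $\beta_j$ of each of its blocks. That port has *class* $(\alpha,\beta_j)$. A uniform port yields a triple distributed as $(u,\alpha,\beta)$, so the classes $(\alpha,\beta)$ and $(\beta,\alpha)$ have equal size.

For each unordered pair $\alpha\ne\beta$, join these two classes by an independent uniformly random perfect matching. This gives a loopless multigraph $G'$ of maximum degree at most $d$. The output $G$ is obtained by merging parallel edges.

Every nonempty class has at least $M$ ports. So a given edge has a parallel edge with probability at most $d^2/(M-1)$. With probability at least $0.99$, merging removes at most an $\eta$ fraction of the edges. For a $\pm1$ labeling $F$ of the vertices, define
$$\operatorname{cor}(F)=\frac2{nd'}\sum_{ab\in E(G')}F(a)F(b).$$
On this event, every $F$ cuts a fraction $\frac12(1-\operatorname{cor}F)+O(\eta)$ of the edges of $G$.

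**Completeness.** Suppose $\lambda$ satisfies a $1-\delta$ fraction of the game. Give every vertex of type $(v,x)$ the label $x_{\lambda(v)}$. Then
$$\operatorname{cor}(F)\le\mathbb E[F(\alpha)F(\beta)]+\eta\le-\rho+4\delta+\eta .$$
This proves the first assertion of Theorem 2.

### 6.2 The random matchings

For a function $F$ on the vertices, let $F_{\alpha\beta}$ be its average over the ports of class $(\alpha,\beta)$. For a vertex set $S$, put
$$e(S)=\mathbb E\big[(\mathbf 1_S)_{\alpha\beta}(\mathbf 1_S)_{\beta\alpha}\big],\qquad h(S)=H(\mu(S))+\eta,$$
where $H$ is the binary entropy in nats.

**Lemma 10.** With probability at least $0.99$, the following holds for every $\ell:\mathcal T\to\{\pm1\}$ and every vertex set $S$. The labeling $F=\ell\cdot(1-2\cdot\mathbf 1_S)$ satisfies
$$\operatorname{cor}(F)\ge\mathbb E[F_{\alpha\beta}F_{\beta\alpha}]-\eta-C\sqrt{e(S)h(S)/d}-C\,h(S)/d .$$

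*Proof.* Fix $\ell$ and $S$. The mean of $\operatorname{cor}(F)$ over the matchings is $\mathbb E[F_{\alpha\beta}F_{\beta\alpha}\mathbf 1_{\alpha\ne\beta}]$.

Let $Z_{\alpha\beta}$ count the edges between types $\alpha$ and $\beta$ that have both ends in $S$. Expand $F(a)F(b)$ and sum over the edges. Only the term containing $\mathbf 1_S(a)\mathbf 1_S(b)$ depends on the matchings. So the deviation of $\operatorname{cor}(F)$ from its mean is $8X/(nd')$, where
$$X=\sum_{\{\alpha,\beta\}}\ell(\alpha)\ell(\beta)\,(Z_{\alpha\beta}-\mathbb EZ_{\alpha\beta}).$$

The variables $Z_{\alpha\beta}$ are independent and hypergeometric. Their total mean is at most $\Sigma=nd'e(S)$. The moment generating function of a hypergeometric variable is at most that of the corresponding binomial [Hoe, Theorem 4]. Hence $\mathbb Ee^{tX}\le e^{t^2\Sigma}$ for $|t|\le1$, and
$$\Pr\Big[X<-2\sqrt{\Sigma\,nh(S)}-2nh(S)\Big]\le e^{-nh(S)}.$$
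A union bound over $\ell$ and $S$ gives failure probability at most $2^{|\mathcal T|}(n+1)e^{-\eta n}$. Since $|\mathcal T|\le n/M$, this is at most $0.01$ for large $M$. ∎

### 6.3 Soundness

Assume that the game has value at most $\delta$ and that the conclusion of Lemma 10 holds. Fix any $\pm1$ labeling $F$. We will show that
$$\operatorname{cor}(F)\ge-\tfrac2\pi\arcsin\rho_*-C\varepsilon_d,\tag{9}$$
which gives the second assertion of Theorem 2.

Let $f(\alpha)$ be the average of $F$ over the vertices of type $\alpha$. Put $\ell=\operatorname{sgn}f$ and $S=\{F\ne\ell\}$.

**Step 1: the averaged cut.** Let $g_u(x)=\mathbb E_{v\sim u}f([v,x]_u)$. Then
$$\mathbb E[f(\alpha)f(\beta)]=\mathbb E_u\langle g_u,T_{-\rho}g_u\rangle .$$

All but an $\eta$ fraction of the functions $g_u$ satisfy the hypothesis of Lemma 9. This is the decoding argument of [KKMO], which we recall. Suppose $\mathrm{Inf}_i^{\le r}(g_u)>\tau$. By convexity, at least a $\tau/2$ fraction of the neighbors $v$ have $\mathrm{Inf}^{\le r}_{\pi_{uv}^{-1}(i)}f(v,\cdot)\ge\tau/2$. Each $v$ has at most $2r/\tau$ coordinates of such influence. Label $u$ by $i$, and label each $v$ by a random such coordinate. If more than an $\eta$ fraction of the $g_u$ failed the hypothesis, the game would have value at least $\eta\tau^2/(4r)>\delta$.

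Let $w_u$ be the vector given by Lemma 9. For the exceptional $u$, take any $\eta$-regular vector. Define
$$z_u([v,x]_u)=\langle w_u,x\rangle,\qquad\Delta_u=f-\operatorname{sgn}z_u,\qquad\kappa=d^{-2}+\mathbb E\big[|\Delta_u(\alpha)|\,|\operatorname{cl}z_u(\alpha)|\big].$$
Since $\mathcal D$ is affine in its first argument, $\kappa=d^{-2}+\mathbb E_u\mathcal D(g_u,w_u)\le3$. Replacing $\rho$ by $\rho_*$ changes the noise stability by $O(d^{-2})$. So Lemma 9 gives
$$\mathbb E[f(\alpha)f(\beta)]\ge-\tfrac2\pi\arcsin\rho_*+c_0\kappa-Cd^{-2}.\tag{10}$$
We will bound the secondary errors by multiples of
$$\mathcal E=\kappa^{5/9}k^{-1/2}+\kappa^{4/9}k^{-1}.$$

**Step 2: the set $S$ lies mostly near the hyperplanes.** Define the *margin* of a type by
$$m(\alpha)=\mathbb E\big[|\operatorname{cl}z_u(\alpha)|\ \big|\ \alpha\big].$$
Since $|\Delta_u(\alpha)|\ge1-|f(\alpha)|=2\Pr[S\mid\alpha]$, we have
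$$\mathbb E[\mathbf 1_Sm]\le\kappa/2 .\tag{11}$$

Given $\alpha,u,v'$, the bits of $\beta$ are independent, each with variance $1-\rho^2$. By Berry–Esseen, every $\eta$-regular linear form in these bits lies in $[-t,t]$ with probability at most $Ct$, for $t\ge\eta$. Also, $m(\beta)\le t$ implies that $|\operatorname{cl}z_{u'}(\beta)|\le2t$ for at least half of the neighbors $u'$ of $v'$. Hence, for $t\ge\eta$,
$$\Pr\big[|\operatorname{cl}z_u(\beta)|\le t\ \big|\ \alpha\big]\le Ct,\qquad\Pr[m(\beta)\le t\mid\alpha]\le Ct .\tag{12}$$
In particular, $\mu\{m\le t\}\le Ct$.

Let $B=\{m\le\kappa^{1/3}\}$. By (11) and (12), splitting at $m=\kappa^{1/2}$ for the first bound,
$$\mu(S)\le C\kappa^{1/2},\qquad\mu(S\setminus B)\le\kappa^{2/3},\qquad e(S)\le\Pr[\alpha,\beta\in B]+2\mu(S\setminus B)\le C\kappa^{2/3}.\tag{13}$$
Similarly, splitting at $|\operatorname{cl}z_u(\beta)|=\kappa^{1/2}$ and at $\kappa^{1/3}$ respectively gives
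$$\mathbb E|\Delta_u(\beta)|\le C\kappa^{1/2},\qquad\mathbb E\big[\mathbf 1_B(\alpha)|\Delta_u(\beta)|\big]\le C\kappa^{2/3}.\tag{14}$$

Since $H(t)\le Ct^{8/9}$ and $\eta\le\kappa$, we have $h(S)\le C\kappa^{4/9}$. Lemma 10 and (13) now give
$$\operatorname{cor}(F)\ge\mathbb E[F_{\alpha\beta}F_{\beta\alpha}]-\eta-C\mathcal E .\tag{15}$$

**Step 3: fluctuations of the neighborhoods.** Put $y_{\alpha\beta}=F_{\alpha\beta}-f(\alpha)$. By symmetry and Cauchy–Schwarz,
$$\mathbb E[F_{\alpha\beta}F_{\beta\alpha}]\ge\mathbb E[f(\alpha)f(\beta)]+2\,\mathbb E[y_{\alpha\beta}f(\beta)]-\mathbb Ey_{\alpha\beta}^2 .\tag{16}$$

For a function $\chi(u,\alpha,\beta)$, define a function $\zeta[\chi]$ on the vertices. Its value at a vertex of type $\alpha$ is the average of $\chi$ over the ports of that vertex, minus $\mathbb E[\chi\mid\alpha]$. The $k$ blocks are independent given $\alpha$, so
$$\mathbb E\big[\zeta[\chi]\mid\alpha\big]=0,\qquad\mathbb E\big[\zeta[\chi]^2\mid\alpha\big]\le\tfrac1k\,\mathbb E[\chi^2\mid\alpha].\tag{17}$$
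If $\chi$ depends only on $(\alpha,\beta)$, then $\mathbb E[y\chi]=\mathbb E[F\,\zeta[\chi]]=\mathbb E[(F-\ell)\,\zeta[\chi]]$. Hence
$$|\mathbb E[y\chi]|\le2\,\mathbb E\big[\mathbf 1_S\,|\zeta[\chi]|\big].\tag{18}$$

Taking $\chi=y$ in (18) and using (17) gives $\mathbb Ey^2\le4\mu(S)/k\le C\mathcal E$.

Next take $\chi=f(\beta)$. Then $\zeta[\chi]=\zeta_1+\zeta_2$, where $\zeta_1=\zeta[\operatorname{sgn}z_u(\beta)]$ and $\zeta_2=\zeta[\Delta_u(\beta)]$. By (13), (14), (17) and $|\Delta_u|\le2$,
$$\mathbb E[\mathbf 1_S|\zeta_2|]\le\sqrt{\mu(S)\,\mathbb E[\mathbf 1_B\zeta_2^2]}+\sqrt{\mu(S\setminus B)\,\mathbb E\zeta_2^2}\le C\kappa^{7/12}k^{-1/2}\le C\mathcal E .$$
Combining these bounds with (10), (15) and (16), we obtain
$$\operatorname{cor}(F)\ge-\tfrac2\pi\arcsin\rho_*+c_0\kappa-4\,\mathbb E[\mathbf 1_S|\zeta_1|]-C\mathcal E-Cd^{-2}.\tag{19}$$

**Step 4: the main term.** This step uses Proposition 7. Fix $\alpha=[v,x]_u$ and $u$. Within a block,
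$$z_u(\beta_j)=-\rho\,z_u(\alpha)+\sqrt{1-\rho^2}\,h_j,\qquad h_j=\sum_i(w_u)_i\,x_i\,\frac{Y^i_j-p}{\sqrt{p(1-p)}} .$$

As $\eta\to0$, the vector $(h_j)_{j\le D}$ converges in law to a Gaussian vector with the correlation matrix of $\mathcal Y$. By the Lindeberg central limit theorem, this convergence is uniform in $R$, $w_u$ and $x$. So for small $\eta$, (T1) and Proposition 7 give
$$\mathbb E\Big(\frac1D\sum_j\operatorname{sgn}h_j\Big)^2\le\frac C{D\sqrt{\log N}} .$$

By Berry–Esseen, $\operatorname{sgn}z_u(\beta_j)\ne\operatorname{sgn}h_j$ with probability at most $C(|\operatorname{cl}z_u(\alpha)|+\eta)$. Now average over $u$. Given $\alpha$, the block average of $\operatorname{sgn}z_u(\beta_j)$ has second moment at most
$$\frac C{D\sqrt{\log N}}+C\,m(\alpha).$$

Write $\varepsilon=\varepsilon_d$, and note that $k^{-2}\le\varepsilon^{3/2}$ for large $d$. Given $\alpha$, the variable $\zeta_1$ is a sum of $k$ independent centered terms, each bounded by $2/k$. If its conditional variance is $\sigma^2$, its conditional fourth moment is therefore at most $3\sigma^4+4\sigma^2/k^2$. Thus
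$$\mathbb E[\zeta_1^2\mid\alpha]\le C(\varepsilon+m/k),\qquad\mathbb E[\zeta_1^4\mid\alpha]\le C(\varepsilon^2+m^2/k^2).$$

By (11),
$$4\,\mathbb E[\mathbf 1_S|\zeta_1|]\le\tfrac12c_0\kappa+\mathbb E\big(4|\zeta_1|-c_0m\big)_+ .$$
We bound the last expectation on two regions.

- The region $m\le\sqrt\varepsilon$ has measure at most $C\sqrt\varepsilon$. On it, $\mathbb E[|\zeta_1|\mid\alpha]\le C\sqrt\varepsilon$. So it contributes at most $C\varepsilon$.
- On the region $m>\sqrt\varepsilon$, use $(a-b)_+\le a^4/b^3$ for $a\ge0$ and $b>0$. Summing $\mu\{m\le t\}\le Ct$ over dyadic scales gives $\mathbb E[m^{-3}\mathbf 1_{m>\sqrt\varepsilon}]\le C/\varepsilon$. So this region contributes at most
$$C\,\mathbb E\Big[\Big(\frac{\varepsilon^2}{m^3}+\frac1{k^2m}\Big)\mathbf 1_{m>\sqrt\varepsilon}\Big]\le C\varepsilon+\frac C{k^2\sqrt\varepsilon}\le C\varepsilon .$$

**Step 5: conclusion.** Substituting into (19) gives
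$$\operatorname{cor}(F)\ge-\tfrac2\pi\arcsin\rho_*+\tfrac12c_0\kappa-C\mathcal E-C\varepsilon_d .$$
By Young's inequality, $C\mathcal E\le\frac12c_0\kappa+C'(k^{-9/8}+k^{-9/5})$ for an absolute constant $C'$. Finally, $k^{-9/8}=O(d^{-171/160})=o(\varepsilon_d)$. This proves (9), and with it Theorem 2. ∎

The gap in Theorem 2 has ratio $(s_*+C\varepsilon_d)/(c_*-Cd^{-2})=\alpha_{GW}+O(\varepsilon_d)$. Together with Theorem 1, this proves the Corollary.
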